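\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title{Unit root $L$-functions of higher rank at non-integral weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dwork's unit root zeta function of a family of varieties over a finite field depends on a $p$-adic weight $s$. Wan proved that it is meromorphic when $s$ is an integer or the $p$-rank is at most one. He asked whether this holds in the remaining cases, at least on the closed unit disc. We show that it does not. For every $p$ we construct a family of curves of genus two whose zeta function is meromorphic on the closed unit disc only at integer weights. For a $p$-adic representation of any rank, we show that meromorphy on this disc holds at all weights and after all base changes exactly when the monodromy group is virtually solvable. We also answer in the negative the corresponding $\ell$-adic question for families of elliptic curves.
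\end{abstract}

\section{Introduction}

Moment zeta functions and their $p$-adic limits measure how the zeta function of a variety changes as the variety moves in a family. Let $f : \mathcal X \to Y$ be a morphism of varieties over the finite field $\F_q$ of characteristic $p$. For a positive integer $k$, the $k$-th moment zeta function is the rational function
\[
Z_k(f,T) := \exp\Big( \sum_{n \geq 1} \frac{T^n}{n} \sum_{y \in Y(\F_{q^n})} \# \mathcal X_y(\F_{q^{nk}}) \Big).
\]
For each prime $\ell$ there is a weight space $W_\ell := \Z/D\Z \times \Z_\ell$, with $D$ a suitable integer prime to $\ell$, in which $\Z$ is dense. When $k$ tends to infinity and converges to $s \in W_\ell$, the series $Z_k(f,T)$ converge to a series $\zeta_{s,\ell}(f,T) \in 1 + T\Z_\ell[[T]]$; see \cite[Section 5]{Wan-Lectures}. These limits are products and quotients of Euler products of the form
\begin{equation}\label{E: Ls}
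L_s(\rho, Y, T) := \prod_{y \in |Y|} \det\big(1 - \rho(\Frob_y)^s \, T^{\deg(y)}\big)^{-1},
\end{equation}
where $\rho : \pi_1(Y) \to GL_r(\Z_\ell)$ is a continuous representation. If $\rho$ is trivial modulo $\ell$, then the weight space of (\ref{E: Ls}) is simply $\Z_\ell$. For example, let $f$ be a family of smooth projective curves of constant $p$-rank $r$, and let $\rho := R^1 f_* \Z_p$. The eigenvalues of $\rho(\Frob_y)$ are the $r$ unit roots of the fibre, and
\begin{equation}\label{E: curves}
\zeta_{s,p}(f,T) = Z(Y,T) / L_s(\rho, Y, T).
\end{equation}

The analytic study of the case $\ell = p$ originates with Dwork \cite{Dwork}, who conjectured that at integer weights these functions are meromorphic on $\C_p$. The conjecture was proved by Wan \cite{Wan-Annals} \cite{Wan-Higher} \cite{Wan-RankOne}. When the $p$-rank is at most one, Wan's method gives meromorphy at every $s \in W_p$. Grosse-Kl\"onne \cite{GK} extended this to a rigid analytic space of weights, and Haessig \cite{Haessig} gave another treatment of the rank one case. For representations which do not come from geometry, meromorphy on $\C_p$ can fail \cite{Wan-Mero}. On the closed unit disc, however, it holds for every representation at every integer weight, and Emerton and Kisin \cite{EK} described the zeros and poles on this disc by $p$-adic \'etale cohomology.

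In higher rank, the known arguments treat one integer weight at a time. Wan asked in \cite[Section 8]{Wan-Higher} whether, as in rank one, the functions at integer weights are quotients of two uniformly continuous and uniformly entire families. In \cite[Question 5.13]{Wan-Lectures} he asked whether $\zeta_{s,p}(f,T)$ is meromorphic, even on the closed unit disc, when $s \notin \Z$ and the $p$-rank exceeds one. He raised the same problem for $\ell \neq p$ in \cite[Questions 5.7 and 5.9]{Wan-Lectures}, and noted that it is open for non-trivial families of elliptic curves. We know of no later progress on these questions.

In this paper we answer them in the negative. By meromorphic on $|T| \leq 1$ we mean a quotient of two power series which converge on that disc.

\begin{theorem}\label{T: GenusTwo}
For every prime $p$ there is a family $f$ of ordinary curves of genus two, parametrized by a smooth connected affine curve over a finite field of characteristic $p$ and having weight space $\Z_p$, such that $\zeta_{s,p}(f,T)$ is meromorphic on $|T| \leq 1$ if and only if $s \in \Z$.
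\end{theorem}

Thus the failure occurs in the smallest possible $p$-rank, on the smallest possible disc, and at every weight not covered by Dwork's conjecture. The question of \cite{Wan-Higher} also has a negative answer, since a limit of uniformly entire functions is entire. Theorem \ref{T: GenusTwo} is a special case of the following result. In the next two statements $Y$ is a smooth connected variety over $\F_q$, and $G$ is the image of a continuous representation $\rho : \pi_1(Y) \to GL_r(\Z_p)$.

\begin{theorem}\label{T: RankTwo}
Suppose $r = 2$ and $G$ is not virtually solvable. Then there is a smooth connected affine curve $Y' \to Y$, on which $\rho$ is trivial modulo $p$, with the following properties.
\begin{enumerate}
\item[(a)] For $s \in \Z_p$, the function $L_s(\rho, Y', T)$ is meromorphic on $|T| \leq 1$ if and only if $s \in \Z$.
\item[(b)] For every integer $k \geq 2$, the function $L_k(\rho, Y', T)$ has at least $k+1$ zeros on $|T| = 1$.
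\end{enumerate}
\end{theorem}

Next, we determine in every rank the representations for which such a failure is possible.

\begin{theorem}\label{T: AnyRank}
Let the rank $r$ be arbitrary.
\begin{enumerate}
\item[(a)] If $G$ is virtually solvable, then $L_s(\rho, Y', T)$ is meromorphic on $|T| \leq 1$ for every variety $Y' \to Y$ and every $s \in W_p$.
\item[(b)] If $G$ is not virtually solvable, then there is an integer $N \geq 1$ with the following property. For every $s \in \Z_p$ with $Ns \notin \Z$ there is a smooth variety $Y' \to Y$, on which $\rho$ is trivial modulo $p$, such that $L_s(\rho, Y', T)$ is not meromorphic on $|T| \leq 1$.
\item[(c)] If $r \geq 2$ and $G$ contains an open subgroup of $SL_r(\Z_p)$, then (b) holds with $N = 1$.
\end{enumerate}
\end{theorem}

Finally, for $\ell \neq p$ no change of base is needed.

\begin{theorem}\label{T: ladic}
Let $\ell \neq p$, and let $f$ be a family of elliptic curves whose $j$-invariant takes infinitely many values. For all but countably many $s \in 2W_\ell$, the function $\zeta_{s,\ell}(f,T)$ is not meromorphic on $|T|_\ell \leq 1$. In particular it is not rational.
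\end{theorem}

We note that the integer $N$ in Theorem \ref{T: AnyRank}{\it (b)} cannot always be 1. If $p$ is odd and $\rho = \Sym^2 \rho_1$, with $\rho_1$ of rank two, of determinant one and trivial modulo $p$, then $\Tr \rho(g)^{1/2} = 1 + \Tr \rho_1(g)$. Likewise the parity condition in Theorem \ref{T: ladic} cannot be dropped. For $p$ odd, the family of all quadratic twists of $f$, parametrized by $Y \times \mathbb G_m$, has $L_s = 1$ at odd weights.

The obstruction is easy to describe. In rank two we have $\Tr \rho^k = \Tr \Sym^k \rho - \Tr(\Sym^{k-2}\rho \otimes \det \rho)$. Suppose a fixed union of discs contains, for all $k$ near $s$, exactly $k+1$ zeros coming from the first term and no pole coming from the second. Then a meromorphic limit would have $s+1$ zeros there. To arrange this we must control Frobenius under all linear algebra operations at once. The main step is Proposition \ref{P: Variation}: after a suitable point is removed from a curve, a summand of the cohomology is governed by a single element of the Iwasawa algebra of the monodromy group, and twisting by characters moves this element in any prescribed direction. The use of Iwasawa algebras as coefficients is standard in noncommutative Iwasawa theory; see Witte \cite{Witte}. The reduction of $\rho^k$ to linear algebra operations is taken from Wan \cite{Wan-Annals}. Our $p$-adic counterexamples depend on the choice of base, and we do not decide what happens for a family given in advance, such as the universal curve.

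\section{$L$-functions}\label{S: L}

We normalize $|p| = 1/p$. A bar denotes base change to $\overline{\F}_q$, and $F$ denotes the geometric Frobenius acting on \'etale cohomology. Let $X$ be a variety over $\F_q$ carrying the representation $\rho$. Let $A$ be the ring of integers of a finite extension of $\Q_p$, and let $\chi$ be a character of $\pi_1(X)$ with values in $A^\times$. Set
\[
S_n(s,\chi) := \sum_{x \in X(\F_{q^n})} \chi(\Frob_x) \Tr \big(\rho(\Frob_x)^s\big),
\]
where $\Frob_x$ is taken relative to $\F_{q^n}$. Then $L_s(\rho, X, T) = \exp \sum S_n(s,1) T^n/n$. As $k \to s$, the powers $g^k$ converge to $g^s$ uniformly on $G$. Hence $S_n(k,\chi) \to S_n(s,\chi)$ uniformly in $n$, and the coefficients of $L_k$ converge uniformly to those of $L_s$.

We will use the following theorem, which was conjectured by Katz.

\begin{theorem}[Emerton--Kisin \cite{EK}]\label{T: EK}
Let $V$ be a lisse sheaf of finite free $A$-modules on $X$. Then
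\[
L(V, X, T) = E(T) \prod_i \det\big(1 - FT \mid H^i_c(\bar X, V) \otimes \Q\big)^{(-1)^{i+1}},
\]
where $E(T)$ converges and has no zero on $|T| \leq 1$.
\end{theorem}

The eigenvalues of $F$ here are units. For $k \in \Z$ the function $g \mapsto \Tr(\rho(g)^k)$ is the character of a virtual representation $\psi^k \rho$. Thus $L_k(\rho, X, T)$ is meromorphic on $|T| \leq 1$.

\subsection{Unit divisors}

A \emph{divisor} is a finitely supported function $m$ from the unit circle of $\C_p$ to $\Z$. For a subset $\Sigma$ of the circle, write $m(\Sigma) := \sum_{\gamma \in \Sigma} m(\gamma)$. We say that a sequence $S_n$ \emph{has divisor} $m$ if
\[
S_n - \sum_\gamma m(\gamma) \gamma^n \longrightarrow 0 \quad \text{as } n \to \infty.
\]
By Theorem \ref{T: EK}, for $k \in \Z$ the sequence $S_n(k,\chi)$ has a divisor $m_k$. Here $m_k(\gamma)$ is the multiplicity of $\gamma$ as an eigenvalue of $F$ on $\sum (-1)^i H^i_c(\bar X, \psi^k \rho \otimes \chi)$.

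\begin{lemma}\label{L: MeroDivisor}
If $L_s(\rho, X, T)$ is meromorphic on $|T| \leq 1$, then $S_n(s,1)$ has a divisor.
\end{lemma}

\begin{proof}
The series $L_s$ lies in $1 + T\Z_p[[T]]$, so it has no zero or pole on $|T| < 1$. By Weierstrass preparation, $L_s = E(T) \prod (1 - \gamma T)^{-m(\gamma)}$ for a divisor $m$ and a unit $E$ of the Tate algebra. The coefficients of $TE'/E$ tend to zero.
\end{proof}

We call a sequence \emph{almost periodic} if it is periodic modulo every power of $p$. The sequences $\sum m(\gamma)\gamma^n$, $n \geq 0$, are almost periodic. An almost periodic sequence $a_n$ satisfies $\sup |a_n| = \limsup |a_n|$.

\begin{proposition}\label{P: Integrality}
Let $k$ run through a sequence of positive integers converging to $s$. Suppose that the supports of all the $m_k$ lie in finitely many disjoint closed discs $\Sigma_1, \ldots, \Sigma_t$ contained in the unit circle. If $S_n(s,\chi)$ has a divisor $m$, then $m_k(\Sigma_i)$ converges $p$-adically to $m(\Sigma_i)$ for each $i$. In particular, the limit is a rational integer.
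\end{proposition}

\begin{proof}
The almost periodic sequence $\sum (m_k - m)(\gamma) \gamma^n$ differs from $S_n(k,\chi) - S_n(s,\chi)$ by a sequence tending to zero. It is therefore bounded by $\sup_n |S_n(k,\chi) - S_n(s,\chi)|$. Hence $\sum (m_k - m)(\gamma) P(\gamma) \to 0$ for every polynomial $P$.

Add the remaining points of the support of $m$ to our list as discs of radius zero, and let $\Sigma$ be the union of all the discs. The values of $m_k - m$ are integers. So it is enough to show that the characteristic function of each disc is a uniform limit of polynomials on $\Sigma$.

We use induction on the number of discs, the case of one disc being clear. After an affine change of variable, we may assume that the centres are integral and that the greatest distance between them is 1. All radii are then less than 1, and the discs fall into at least two groups according to their residue class. Fix a group. Choose a polynomial $P$ with integral coefficients whose reduction is 1 on the class of this group and 0 on the classes of the others. Then $P^{p^n}$ converges uniformly on $\Sigma$ to the characteristic function of the group. We multiply this function by the polynomials which the induction hypothesis provides for the group.
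\end{proof}

\subsection{Solvable monodromy}

\begin{proof}[Proof of Theorem \ref{T: AnyRank}, part (a)]
We may replace $\rho$ by its semisimplification. The identity component of the Zariski closure $\mathbf G$ of $G$ is then a torus. Hence the irreducible representations $\vartheta$ of $\mathbf G$ have dimension at most the number of components of $\mathbf G$. Write $\psi^k \rho = \sum n_\vartheta \vartheta$. Identify $\overline{\Q}_p$ with $\C$ and integrate $|\Tr g^k|^2$ over a maximal compact subgroup of $\mathbf G(\C)$. This gives $\sum n_\vartheta^2 \leq r^2$.

The group $G$ has an open normal pro-$p$ subgroup, so it has only finitely many irreducible representations over $\overline{\F}_p$. Reducing a lattice, we see that the total dimension of $H^*_c(\bar Y', \vartheta)$ is at most a constant times $\dim \vartheta$. By Theorem \ref{T: EK} we may therefore write $L_k(\rho, Y', T) = E_k P_k / Q_k$. Here $E_k$ is a unit of the Tate algebra, and $P_k$, $Q_k$ are coprime polynomials with constant term 1, with all roots on the unit circle, and with degrees bounded independently of $k$. By uniqueness and Galois invariance, all three factors lie in $1 + T\Z_p[[T]]$.

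Let $k \to s$ along a sequence on which $P_k \to P$ and $Q_k \to Q$. The coefficients of $E_k = L_k Q_k / P_k$ converge uniformly to those of $E := L_s Q/P$. So the coefficients of $E$ tend to zero, and $L_s = EP/Q$ is meromorphic on $|T| \leq 1$.
\end{proof}

\section{Families over a punctured curve}\label{S: Curve}

{\bf Reduction to a curve.} From now until Section \ref{SS: ladic}, we assume that $G$ is not virtually solvable. Viewing a variety over $\F_{q^e}$ as a variety over $\F_q$ replaces $T$ by $T^e$, which does not affect meromorphy on $|T| \leq 1$. So we may enlarge $\F_q$ freely. Let $\deg : \pi_1(Y) \to \widehat{\Z}$ be the homomorphism sending $\Frob_y$ to $\deg(y)$.

\begin{lemma}\label{L: Reduction}
In proving Theorems \ref{T: RankTwo} and \ref{T: AnyRank}(b),(c), we may assume that $Y$ is a smooth, affine, geometrically connected curve and that $\rho = \rho_0 \cdot z^{\deg}$, where:
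\begin{enumerate}
\item the groups $\pi_1(Y)$ and $\pi_1(\bar Y)$ have the same image $H \subset 1 + p^2 M_r(\Z_p)$ under $\rho_0$;
\item the Lie algebra of $H$ is reductive, with derived algebra $\fs \neq 0$;
\item $z \in 1 + p^2 M_r(\Z_p)$ is semisimple and commutes with $H$.
\end{enumerate}
If $r = 2$, or if $G$ contains an open subgroup of $SL_r(\Z_p)$, then $\fs = \mathfrak{sl}_r$ and $z$ is a scalar. Furthermore, $H$ may be replaced by any of its open subgroups.
\end{lemma}

\begin{proof}
Pass to a finite \'etale cover on which $\rho$ is trivial modulo $p$. Replace $\rho$ by a lattice in its semisimplification, which does not change $L_s$, and pass to a cover on which it is trivial modulo $p^2$. The Lie algebra of $G$ now acts semisimply. It is therefore of the form $\mathfrak z \oplus \fs$, where the centre $\mathfrak z$ consists of semisimple matrices and $\fs \neq 0$ is semisimple. The remaining steps only replace $G$ by open subgroups.

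We may assume that $Y$ is affine and geometrically connected. The image $H$ of $\pi_1(\bar Y)$ is a finitely generated pro-$p$ group, so its Frattini subgroup is open. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jouanolou}, $\bar Y$ contains a smooth connected curve over which the cover defined by the Frattini subgroup stays connected. This curve has geometric monodromy group $H$. We enlarge $\F_q$ and replace $Y$ by it.

Let $Z$ be the central subgroup $G \cap \exp(\mathfrak z \cap p^2 M_r(\Z_p))$. Since $G/H$ is abelian, $ZH$ is open in $G$. After enlarging $\F_q$ we have $G = ZH$. Write the image of an element of degree one as $zh$ with $z \in Z$ and $h \in H$, and put $\rho_0 := \rho \cdot z^{-\deg}$. Lastly, an open subgroup of $H$ defines, through $\rho_0$, a geometrically connected cover of $Y$.
\end{proof}

\noindent{\bf The puncture.} Let $\Gamma$ be a finite quotient of $H$, to be chosen later. The cover of $Y$ with group $\Gamma$ is geometrically connected. By Chebotarev's theorem, for every large $d$ there is a closed point $y$ of degree $d$ whose Frobenius is trivial in $\Gamma$. We take $d$ to be a prime, greater than $p$, and so large that no primitive $d$-th root of unity is an eigenvalue of $F$ on $H^1_c(\bar Y, \F_p)$. Fix a primitive $d$-th root of unity $\omega \in \overline{\Q}_p$, and set
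\[
X := Y - \{y\}, \qquad \kk := \text{the residue field of } \Z_p[\omega].
\]
Since $d > p$, the residue of $\omega$ does not lie in $\F_p$.

\bigskip\noindent{\bf Coefficients.} A \emph{coefficient ring} is a commutative local $\Z_p[\omega]$-algebra $A$, finite as a $\Z_p$-module, with residue field $\kk$. We denote its maximal ideal by $\mm$. A \emph{twist} is a continuous character $\chi : \pi_1(X) \to 1 + \mm$. Let $V$ be a finitely generated $A$-module with a continuous action of $H$. We view $V$ as a sheaf on $Y$ by means of $\rho_0$, and set
\[
\cH(V,\chi) := H^1_c(\bar X, V \otimes \chi).
\]
Let $\cH_\omega(V,\chi)$ be the largest direct summand on which $F - \omega$ is topologically nilpotent.

\subsection{Computing cohomology}

The group $H^0_c$ vanishes because $X$ is affine. The groups $H^i_c$ with $i \geq 2$ vanish because a curve over $\overline{\F}_q$ has $p$-cohomological dimension at most one. Hence $\cH(V,\chi)$ and $\cH_\omega(V,\chi)$ are exact functors of $V$.

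\begin{proposition}\label{P: Cohomology}
Let $A$ be a coefficient ring and $\chi$ a twist.
\begin{enumerate}
\item[(a)] The limit $M := \varprojlim \cH_\omega(R,\chi)$, taken over the finite quotient rings $R$ of $A[[H]]$, is a free right $A[[H]]$-module of rank one. Let $e$ be a generator, and write $Fe = \omega e u$ with $u \in A[[H]]$. Then there is a functorial isomorphism $\cH_\omega(V,\chi) \cong V$ under which $F$ corresponds to $\omega u$.
\item[(b)] If $\chi = 1$, then the image of $u$ in $A[\Gamma]$ is 1.
\item[(c)] Suppose $A$ is a discrete valuation ring. There are finitely many closed discs in the unit circle, of a common radius in $[\,|p|, 1)$ and outside the residue class of $\omega$, with the following property. If $V$ is torsion free and $H$ acts trivially on $V/\mm V$, then they contain all eigenvalues of $F$ on $\cH(V,\chi)/\cH_\omega(V,\chi)$.
\end{enumerate}
\end{proposition}

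\begin{proof}
Suppose first that $\chi = 1$ and that $H$ acts on $V$ through $\Gamma$. We have an exact sequence
\[
0 \longrightarrow \bigoplus_{\bar y \mid y} V_{\bar y} \longrightarrow \cH(V,1) \longrightarrow H^1_c(\bar Y, V) \longrightarrow 0.
\]
Since $H$ is pro-$p$, the only simple module is $\kk$. By the choice of $d$, the map $F - \omega$ is therefore bijective on the last term. On the first term $F$ permutes the $d$ summands cyclically, and $F^d = 1$. As $d$ is prime to $p$, it follows that $\cH_\omega(V,1) \cong V$, with $F$ acting as $\omega$. This gives (b) once (a) is known. It also shows that $\cH_\omega(\kk,\chi)$ is one-dimensional for every twist.

By exactness, $\cH_\omega(\,\cdot\,,\chi)$ preserves length, and $\cH_\omega(V,\chi) = \cH_\omega(R,\chi) \otimes_R V$ for every finite $R$-module $V$. Taking $V = \kk$, Nakayama's lemma shows that $\cH_\omega(R,\chi)$ is a cyclic module over the local ring $R$. It has the same length as $R$, so it is free. Passing to the limit gives (a), the isomorphism being $v \mapsto e \otimes v$.

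For (c), let $P \in \Z_p[T]$ be a monic lift of the characteristic polynomial of $F$ on $H^1_c(\bar X, \F_p)$. By exactness, $\cH(V,\chi)$ is torsion free and its reduction is $H^1_c(\bar X, \F_p) \otimes V/\mm V$. So every eigenvalue $\gamma$ satisfies $|P(\gamma)| \leq |\varpi|$, where $\varpi$ is a uniformizer of $A$. Thus $\gamma$ lies within $|\varpi|^{1/\deg P}$ of a root of $P$.
\end{proof}

We call $u$ a \emph{Frobenius element} for $\chi$. It is determined up to conjugation. Let $A \to A'$ be a surjection of coefficient rings. Then the image of a Frobenius element for $\chi$ is a Frobenius element for the image of $\chi$. Every one arises in this way, since generators lift.

\subsection{Frobenius}

We now show that the Frobenius element can be moved at will. Elements of $H^1(X,\F_p)$ are viewed as homomorphisms $\pi_1(X) \to \F_p$.

\begin{proposition}\label{P: Variation}
Let $A$ be a coefficient ring which is a discrete valuation ring, and let $0 \neq \tau \in \mm$. Let $u$ be a Frobenius element for a twist $\chi$, and let $w \in \kk[\Gamma]$. Then there is $\eta \in H^1(X,\F_p)$ with the following property. If $a \in \F_p$, and $\chi'$ is a twist with $\chi' \equiv \chi \cdot (1 + a\tau\eta)$ modulo $\tau\mm$, then $\chi'$ has a Frobenius element $u'$ such that
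\[
u' = u + a \tau w \quad \text{in } (A/\tau\mm)[\Gamma].
\]
\end{proposition}

\begin{proof}
Let $B := A \oplus \kk\xi$ with $\xi^2 = 0$. Given $\eta$, consider the twist $\chi \cdot (1 + \xi\eta)$ over $B$. Lifting the generator $e$ which defines $u$, we obtain a Frobenius element of the form $u + \xi v$. Let $w_\eta$ be the image of $v$ in $\kk[\Gamma]$. The homomorphism $B \to A/\tau\mm$ sending $\xi$ to $a\tau$ shows that the assertion holds with $w_\eta$ in place of $w$. It remains to prove that $\eta \mapsto w_\eta$ is surjective.

We use cohomology with compact support over $\F_q$ itself. For a finite $p$-primary lisse sheaf $\mathcal F$ on $X$, the groups $H^1_c(X,\mathcal F)$ and $H^2_c(X,\mathcal F)$ are the kernel and the cokernel of $F - 1$ on $H^1_c(\bar X,\mathcal F)$. In particular $H^2_c(X, \,\cdot\,)$ is right exact. Put $\cR := \kk[\Gamma] \otimes \omega^{-\deg}$. By Proposition \ref{P: Cohomology}{\it (b)}, both $H^1_c(X,\cR)$ and $H^2_c(X,\cR)$ are identified with the free module $\bar e\, \kk[\Gamma]$, where $\bar e$ is the image of $e$. The exact sequence
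\[
0 \longrightarrow \cR \xrightarrow{\ \xi\ } \cR \otimes_\kk \kk[\xi] \otimes (1 + \xi\eta) \longrightarrow \cR \longrightarrow 0
\]
gives a connecting map $\delta_\eta : H^1_c(X,\cR) \to H^2_c(X,\cR)$. It is right $\kk[\Gamma]$-linear, and by the snake lemma $\delta_\eta(\bar e) = \pm \bar e w_\eta$. So it suffices to find one generator $e_0$ of $H^1_c(X,\cR)$ for which $\eta \mapsto \delta_\eta(e_0)$ is surjective.

For a smooth connected affine curve $U$ over $\F_q$ there is an exact sequence \cite[II.2.3]{Milne}
\begin{equation}\label{E: boundary}
H^i(U,\mathcal F) \longrightarrow \bigoplus_v H^i(K_v,\mathcal F) \xrightarrow{\ \sum \partial_v\ } H^{i+1}_c(U,\mathcal F) \longrightarrow H^{i+1}(U,\mathcal F),
\end{equation}
where $K_v$ runs over the local fields at the places missing from $U$. For any one such place $v_0$, the map
\begin{equation}\label{E: approx}
H^1(U,\F_p) \longrightarrow \bigoplus_{v \neq v_0} H^1(K_v,\F_p)
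\end{equation}
is surjective. Indeed, the Artin--Schreier class of an element of $K_v$ depends only on its polar part and constant term. By Riemann--Roch, these may be prescribed at all $v \neq v_0$ for a function on $U$. Also $H^2(U,\F_p) = 0$, since $U$ is affine. It follows from (\ref{E: boundary}) and (\ref{E: approx}) that
\begin{equation}\label{E: onto}
\partial_{v_0} : H^1(K_{v_0},\F_p) \longrightarrow H^2_c(U,\F_p) \quad \text{is surjective.}
\end{equation}

The sheaf $\cR$ is constant over $K_y$, so $H^0(K_y,\cR) = \kk[\Gamma]$. Since $Y$ is affine, $y$ is not the only place missing from $X$. Hence (\ref{E: boundary}) shows that $\partial_y : \kk[\Gamma] \to H^1_c(X,\cR)$ is injective, and therefore bijective. Take $e_0 := \partial_y(1)$. Boundary maps commute with connecting maps up to sign, so
\[
\delta_\eta(e_0) = \pm \partial_y(\eta_y \cdot 1),
\]
where $\eta_y \in H^1(K_y,\F_p)$ is the restriction of $\eta$. By (\ref{E: approx}), $\eta_y$ may be any class.

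The order of $\Gamma$ is prime to $d$. So the homomorphism $\pi_1(X) \to \Gamma \times \mu_d$ given by $\rho_0$ and $\omega^{-\deg}$ is surjective. It defines a \emph{connected} cover $U \to X$, in which $y$ splits completely. The direct image of $\F_p$ is the sheaf $\F_p[\Gamma \times \mu_d]$, and this maps onto $\cR$. Its section 1 over $K_y$ is the characteristic function of a place $v_0$ above $y$, with $K_{v_0} = K_y$. Thus $\eta_y \mapsto \partial_y(\eta_y \cdot 1)$ is the composition
\[
H^1(K_{v_0},\F_p) \xrightarrow{\ \partial_{v_0}\ } H^2_c(U,\F_p) = H^2_c(X,\F_p[\Gamma \times \mu_d]) \longrightarrow H^2_c(X,\cR).
\]
The first map is surjective by (\ref{E: onto}), and the second by right exactness.
\end{proof}

\subsection{$L$-functions of rank two}

To treat all weights with a single curve, we need to locate the eigenvalues of a Frobenius element to arbitrary precision. We do this by diagonalizing it inside an enveloping algebra.

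Let $A$ be the ring of integers of a finite extension of $\Q_p$. Let $\cU$ be the $p$-adic completion of the enveloping algebra of $\mathfrak{gl}_2(A)$, with its $p$-adic norm $|\cdot|$. In terms of the matrix units, set
\[
\theta := e_{11}, \qquad t := e_{11} + e_{22}, \qquad C := (e_{11} + 1) e_{22} - e_{21} e_{12}.
\]
The elements $t$ and $C$ are central. Every $E \in \cU$ is uniquely a convergent sum $\sum_{j \in \Z} E_j$ with $[\theta, E_j] = jE_j$. We call $E_j$ the component of weight $j$. By the Poincar\'e--Birkhoff--Witt theorem, the elements of weight zero form the commutative Tate algebra $\cU_0 = A\langle \theta, t, C \rangle$. For $\sigma > 0$ define the submultiplicative norm
\[
\|E\|_\sigma := \sup_j |E_j| \, 2^{\sigma |j|_\infty},
\]
where $|j|_\infty$ is the usual absolute value. The next lemma is proved by a KAM iteration, modelled on those of Craig \cite{Craig} and P\"oschel \cite{Poschel} for almost periodic Schr\"odinger operators.

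\begin{lemma}\label{L: KAM}
Let $E \in \cU$ satisfy $\|E\|_1 < 1/8$. Then $\theta + E$ is conjugate, by a unit of $\cU$, to an element $D \in \cU_0$ with $|D - \theta - E_0| \leq 4 \|E\|_1^2$.
\end{lemma}

\begin{proof}
Consider a sum $D + R$, where $D \in \cU_0$, $|D - \theta| < 1$, and $R_0 = 0$. If $S_j$ has weight $j \neq 0$, then
\[
[D, S_j] = S_j \cdot \big( D(\theta + j, t, C) - D(\theta, t, C) \big).
\]
The last factor is $j$ times a unit of $\cU_0$. So we may solve $[D,S] = -R$ with $|S_j| \leq |j|_\infty |R_j|$. For $0 < \sigma' < \sigma$ this gives $\|S\|_{\sigma'} \leq (\sigma - \sigma')^{-1} \|R\|_\sigma$. If this bound is less than 1, then $1 + S$ is a unit and
\[
(1+S)^{-1} (D + R)(1 + S) = D + (1+S)^{-1} R S.
\]
The last term has $\sigma'$-norm at most $(\sigma - \sigma')^{-1} \|R\|_\sigma^2$. We add its component of weight zero to $D$ and repeat.

Start with $D = \theta + E_0$, $R = E - E_0$ and $\sigma = 1$. At the $i$-th step, $i \geq 0$, decrease $\sigma$ by $2^{-i-2}$. The successive remainders are bounded by $\beta_0 := \|E\|_1$ and $\beta_{i+1} := 2^{i+2} \beta_i^2$. Thus $2^{i+3} \beta_i = (8\beta_0)^{2^i}$. Hence the elements $S$ have norm less than 1 and tend to zero, so the product of the units $1 + S$ converges. The total change in $D$ is at most $\beta_1 = 4\beta_0^2$.
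\end{proof}

\begin{proof}[Proof of Theorem \ref{T: RankTwo}]
We are in the situation of Lemma \ref{L: Reduction}. The scalar $z$ only replaces $T$ by $z^s T$, so we may assume $\rho = \rho_0$.

\medskip\noindent{\it The curve.} Let $\epsilon$ be a high power of $p$. The constants implied by $O(\cdot)$ below depend only on $p$. Put $h := e_{11} - e_{22}$ and
\[
h_0 := \exp(\epsilon h), \qquad h_+ := \exp(p^2 \epsilon e_{12}), \qquad h_- := \exp(p^2 \epsilon e_{21}).
\]
These matrices lie in $H$. Replace $H$ by its open subgroup of elements congruent to a power of $h_0$ modulo $p^2\epsilon$. Every $g \in H$ is then $\exp(\epsilon x(g))$ with $x(g) \in \Z_p h + p^2 M_2(\Z_p)$. Let $\Gamma$ be the image of $H$ in $GL_2(\Z/\epsilon^2\Z)$. Then $x(g)$ modulo $\epsilon$ depends only on the image of $g$ in $\Gamma$. Choose $y$, $\omega$ and $X$ for this $\Gamma$.

Let $A := \Z_p[\omega,\zeta_p]$ and $\pi := \zeta_p - 1$. Apply Proposition \ref{P: Variation} to the trivial twist, with $\tau = \pi$ and
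\[
w := h_0 + \omega (h_+ - 1)(h_- - 1).
\]
Let $\eta$ be the resulting class and put $\chi := \zeta_p^{\eta}$. For each $a \in \F_p$, the twist $\chi^a$ has a Frobenius element whose image in $(A/\pi^2)[\Gamma]$ is $1 + a\pi w$. In particular $\eta \neq 0$. Let $Y' \to X$ be the cyclic cover of degree $p$ defined by $\eta$.

For $k \geq 2$ put $V_k := \Sym^k A^2$ and $V_k' := \Sym^{k-2} A^2 \otimes \det$, so that $\psi^k \rho = V_k - V_k'$. For $V$ equal to either of these,
\[
H^1_c(\bar Y', V) \otimes \Q = \bigoplus_{a \in \F_p} \cH(V,\chi^a) \otimes \Q.
\]
The element $w$ acts on $V/\pi V$ as the identity. So the eigenvalues of $F$ on $\cH_\omega(V,\chi^a)$ lie in the disc
\begin{equation}\label{E: adisc}
|\gamma - \omega(1 + a\pi)| \leq |\pi|^2.
\end{equation}
These $p$ discs are disjoint. We study the one with $a = 1$, and write $u$ for the corresponding Frobenius element.

\medskip\noindent{\it Expansion of $u$.} View $u$ as an $A$-valued measure on $H$. There is $v \in A[H]$ such that $u = 1 + \pi w + \pi^2 v$ in $A[\Gamma]$. Note that $x(h_+h_-) \equiv p^2 e_{12} + p^2 e_{21}$ modulo $\epsilon$. Let $\varphi$ be a polynomial function on $M_2(A)$ with coefficients in $A$ and with $\varphi(0) = 0$. Then, modulo $\epsilon$,
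\begin{equation}\label{E: moments}
\begin{split}
\int \varphi(x)\, du \equiv \pi \varphi(h) &+ \pi\omega \big( \varphi(p^2 e_{12} + p^2 e_{21}) - \varphi(p^2 e_{12}) - \varphi(p^2 e_{21}) \big) \\
&+ \pi^2 \int \varphi(x)\, dv.
\end{split}
\end{equation}
In particular these integrals are divisible by $\pi$. Put $u_0 := \int du$. For $n \geq 1$ put $u_n := \pi^{-1} \int x^n \, du \in \cU$, the power being taken in $\cU$. On every $V_k$ and $V_k'$, the element $u$ acts as
\[
u_0 + \pi \sum_{n \geq 1} \frac{\epsilon^n}{n!} u_n.
\]

Let $\mathfrak L := Ah + p^2 M_2(A)$. By (\ref{E: moments}) we have $u_1 \in h + \pi\mathfrak L$. Thus $u_1 \equiv \beta h$ modulo $\pi p^2$ for some $\beta \in 1 + \pi A$, and the matrix $(u_1 + \beta)/2\beta$ is congruent to $e_{11}$ modulo $\pi p^2/2$. By Hensel's lemma, $u_1$ is diagonalized by a matrix congruent to 1 modulo $\pi p^2/2$. Since $h = 2e_{11} - 1$ as a matrix, conjugation by this matrix is the identity on $\mathfrak L/\pi\mathfrak L$. We make this change of basis in $A^2$. Then
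\[
u_1 = \lambda\theta + \lambda' t, \qquad \lambda \in 2(1 + \pi A), \quad \lambda' \in A.
\]
The off-diagonal entries of elements of $\mathfrak L$ lie in $p^2 A$, and the change of basis alters them by elements of $\pi p^2 A$. Let $\varphi(x) := x_{12}x_{21}$, computed in the new basis. Then (\ref{E: moments}) gives
\[
b := \pi^{-1} \int x_{12} x_{21} \, du \ \in \ p^4 \omega (1 + \pi A).
\]
Now $e_{12}e_{21} + e_{21}e_{12} + 2C$ is a polynomial in $\theta$ and $t$. So the component of weight zero of $u_2$ lies in $-2bC + A[\theta,t]$.

We may write the above expansion as $u_0 + \pi\epsilon\lambda' t + \pi\epsilon\lambda(\theta + E)$, where
\[
E := \sum_{n \geq 2} \frac{\epsilon^{n-1}}{\lambda \, n!} u_n.
\]
The weights in $u_n$ lie between $-n$ and $n$. Hence $\|E\|_1 = O(|\epsilon|)$, and the terms with $n \geq 3$ are $O(|\epsilon|^2)$. Put $c := -\epsilon b/\lambda$. Then $|c| = |p^4\epsilon/2|$ and
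\begin{equation}\label{E: direction}
c \in \Q_p^\times \cdot \omega(1 + \pi A).
\end{equation}
If $\epsilon$ was chosen small enough, Lemma \ref{L: KAM} shows that $\theta + E$ is conjugate to
\begin{equation}\label{E: normalform}
D(\theta,t,C) = \theta + D_1(\theta,t) + cC + D_2(\theta,t,C), \qquad |D_1| < 1, \quad |D_2| < |c|.
\end{equation}

\medskip\noindent{\it Eigenvalues.} The algebra $\cU$ acts on $V_k$ and on $V_k'$. On $V_k$ we have $t = k$ and $C = 0$, and $\theta$ has eigenvalues $0, \ldots, k$. On $V_k'$ we have $t = k$ and $C = k$, and $\theta$ has eigenvalues $1, \ldots, k-1$. Put
\[
\Phi(\theta,t,C) := \omega\big(u_0 + \pi\epsilon\lambda' t + \pi\epsilon\lambda D(\theta,t,C)\big) \in A\langle \theta,t,C \rangle.
\]
By Proposition \ref{P: Cohomology}, the eigenvalues of $F$ on $\cH_\omega(V_k,\chi)$ are $\Phi(i,k,0)$ for $0 \leq i \leq k$. Those on $\cH_\omega(V_k',\chi)$ are $\Phi(i,k,k)$ for $1 \leq i \leq k-1$.

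Let $s, i, i' \in \Z_p$ with $s \neq 0$. By (\ref{E: normalform}),
\[
D(i,s,s) - D(i',s,0) = (i - i')(1 + \alpha) + cs(1 + \alpha'), \qquad \alpha, \alpha' \in \pi A.
\]
The residue of $\omega$ is not in $\F_p$. So by (\ref{E: direction}) the ratio of the two terms is never congruent to $-1$ modulo $\pi$, and the sum has absolute value at least $|cs|$. Consequently the compact sets
\[
\Sigma := \Phi(\Z_p, s, 0) \qquad \text{and} \qquad \Sigma' := \Phi(\Z_p, s, s)
\]
are at distance at least $|\pi\epsilon\lambda cs| > 0$ from each other. Taking $s = k$, we see that the $k+1$ eigenvalues on $\cH_\omega(V_k,\chi)$ are not cancelled in $L_k(\rho,Y',T)$. This proves (b).

Now fix any $s \neq 0$ and a positive radius less than $|\pi\epsilon\lambda cs|$. Cover $\Sigma$ and $\Sigma'$ by finitely many closed discs of this radius, centred at their points. For $k$ close to $s$, the discs around $\Sigma$ contain the numbers $\Phi(i,k,0)$, and those around $\Sigma'$ contain the numbers $\Phi(i,k,k)$. Adjoin the discs (\ref{E: adisc}) with $a \neq 1$ and those of Proposition \ref{P: Cohomology}{\it (c)}. We obtain finitely many disjoint discs which contain the supports of the divisors $m_k$ of $Y'$. The total value of $m_k$ on the discs around $\Sigma$ is $-(k+1)$, and this converges to $-(s+1)$. If $L_s(\rho,Y',T)$ is meromorphic on $|T| \leq 1$, then Lemma \ref{L: MeroDivisor} and Proposition \ref{P: Integrality} give $s \in \Z$. The converse is Theorem \ref{T: EK}.
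\end{proof}

\begin{proof}[Proof of Theorem \ref{T: GenusTwo}]
Let $Y$ be a component of the ordinary locus in the moduli space of curves of genus two with a level structure of order at least 3 and prime to $p$. The $p$-adic monodromy group of the generic ordinary curve of genus $g$ is $GL_g(\Z_p)$ (\cite{Ekedahl}; see also \cite[Section 4]{AP}). So the image of $\rho = R^1 f_* \Z_p$ is open in $GL_2(\Z_p)$. Pull back the universal curve to the curve $Y'$ of Theorem \ref{T: RankTwo}, and use (\ref{E: curves}).
\end{proof}

\section{Other families}

\subsection{Higher rank}

In higher rank we will make the Frobenius element approximate the Casimir operator. This needs more precision than a character of order $p$ provides. We use instead the unit root character of a Dwork family. Put $n := p^2$, and for $\lambda \in \mathbb A^1$ define
\[
\mathcal Z_\lambda := \{ x \in \mathbb A^n \mid x_1 \cdots x_n = \lambda (x_1 + \cdots + x_n)^n \}.
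\]

\begin{lemma}\label{L: Dwork}
There is a continuous character $\kappa : \pi_1(\mathbb A^1_{\F_p}) \to \Z_p^\times$ such that, for every power $Q$ of $p$ and every $\lambda \in \F_Q$,
\begin{align*}
\# \mathcal Z_\lambda(\F_Q) &\equiv (-1)^{p+1} \kappa(\Frob_\lambda) \pmod{Q}, \\
\kappa(\Frob_\lambda) &\equiv 1 + (-p)^{p+1} \Tr_{\F_Q/\F_p}(\lambda) \pmod{p^{p+2}}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\lambda \neq 0$. Let $N_a$ be the number of $x \in (\F_Q^*)^n$ with $\sum x_i = a$, so that $N_0 - N_1 = (-1)^n$. The points of $\mathcal Z_\lambda$ with $\sum x_i = 0$ number $Q^{n-1} - N_0$. By the usual evaluation of Jacobi sums, the other points number
\[
N_1 + \sum_{\mu \neq 1} \mu(\lambda)^{-1} g(\mu)^n / g(\mu^n).
\]
Here $\mu$ runs over the characters of $\F_Q^*$, and $g(\mu)$ is the Gauss sum for an additive character $\Psi$ which factors through the trace. Since $n$ is a power of $p$, we have $g(\mu^n) = g(\mu)$. Adding the two counts gives
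\[
\# \mathcal Z_\lambda(\F_Q) = Q^{n-1} + (Q-1) \mathrm{Kl}(\lambda), \qquad \mathrm{Kl}(\lambda) := \sum_{x_1 \cdots x_{n-1} = \lambda} \Psi(x_1 + \cdots + x_{n-1}).
\]
This Kloosterman sum is a nondegenerate toric sum with Hodge slopes $0, 1, \ldots, n-2$. By \cite{AS-Newton}, $(-1)^n \mathrm{Kl}(\lambda)$ is the sum of one unit root and of numbers divisible by $Q$. Put
\[
\mathcal G(\Lambda) := \sum_{j \geq 0} \frac{(-p)^{(p+1)j}}{(j!)^{n-1}} \Lambda^j, \qquad \mathcal F(\Lambda) := \mathcal G(\Lambda)/\mathcal G(\Lambda^p).
\]
By \cite[Theorem 1.3]{AS-Unit}, $\mathcal F$ converges on $|\Lambda| \leq 1$, and the unit root is the product of the values of $\mathcal F$ at $\hat\lambda, \hat\lambda^p, \ldots, \hat\lambda^{Q/p}$, where $\hat\lambda$ is the Teichm\"uller lift.

The coefficient of $\Lambda^j$ in $\mathcal G$ has order $p+1$ times the sum of the $p$-adic digits of $j$. When $j$ is a power of $p$, this coefficient is $(-p)^{p+1}$ times the $(n-1)$-st power of a unit of $\Z_p$. Hence, modulo $p^{p+2}$, we have $\mathcal G \equiv 1 + (-p)^{p+1} \sum_i \Lambda^{p^i}$ and $\mathcal F \equiv 1 + (-p)^{p+1}\Lambda$. So $\mathcal F$ defines a unit root $F$-crystal of rank one on $\mathbb A^1$. We let $\kappa$ be the associated character \cite[4.1.1]{Katz}. Finally, for $\lambda = 0$ we have $\kappa(\Frob_0) = 1$ and $\#\mathcal Z_0(\F_Q) = Q^n - (Q-1)^n$.
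\end{proof}

We return to the situation of Section \ref{S: Curve}, with $A := \Z_p[\omega]$.

\begin{proposition}\label{P: Prescribe}
Let $w \in p^{p+1}\Z_p[H]$ and $M \geq p+1$. There are a twist $\chi$ and a variety $Z \to X$ with the following properties.
\begin{enumerate}
\item[(a)] Some Frobenius element for $\chi$ has image $1 + w$ in $(A/p^M)[\Gamma]$.
\item[(b)] If $L_s(\rho,Z,T)$ is meromorphic on $|T| \leq 1$, then the sequence $S_n(s,\chi)$ attached to $X$ has a divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $\chi$ by induction on $M$, as a finite product of pullbacks $g_i^*\kappa$ by functions $g_i : X \to \mathbb A^1$. For $M = p+1$ take $\chi = 1$. Every $\eta \in H^1(X,\F_p)$ is the Artin--Schreier class of a function on $X$. So by Lemma \ref{L: Dwork} there is a function $g$ with
\[
(g^*\kappa)^{p^{M-p-1}} \equiv 1 + p^M \eta \pmod{p^{M+1}}.
\]
Proposition \ref{P: Variation}, with $\tau = p^M$, now gives the step from $M$ to $M+1$.

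Let $Z$ be the fibre product over $X$ of the families $g_i^*\mathcal Z$. Its fibre over $x \in X(\F_{q^n})$ has $\pm\chi(\Frob_x)$ points modulo $q^n$, with a fixed sign. So (b) follows from Lemma \ref{L: MeroDivisor}.
\end{proof}

Let $\Omega$ be the Casimir element of $\fs$ for the Killing form. Fix a Cartan subalgebra of $\fs \otimes \overline{\Q}_p$ and a system of positive roots, with half-sum $\delta$. Define polynomial functions of a weight $\nu$ by
\[
c(\nu) := (\nu, \nu + 2\delta), \qquad \Delta(\nu) := \prod_{\alpha > 0} \frac{(\nu + \delta, \alpha)}{(\delta,\alpha)}.
\]

\begin{lemma}\label{L: Casimir}
Let $V$ be a finite-dimensional representation of $\fs \otimes \overline{\Q}_p$, and let $\nu$ run over its weights, counted with multiplicity.
\begin{enumerate}
\item[(a)] The virtual multiplicity of an eigenvalue $c$ of $\Omega$ on $\psi^k V$ is $\sum_{c(k\nu) = c} \Delta(k\nu)$.
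\item[(b)] If $V$ is non-trivial, there is a rational number $C_V > 0$ such that $\sum_\nu (\nu,\delta)\Delta(k\nu) = C_V k$ as polynomials in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathrm{ch}_\nu$ be the quotient in Weyl's character formula, formed with an arbitrary weight $\nu$. It is zero or, up to sign, an irreducible character. Its virtual dimension is $\Delta(\nu)$ and its Casimir eigenvalue is $c(\nu)$. Let $a(\nu)$ be any function invariant under the Weyl group. Multiplying by Weyl's denominator, we see that
\[
\sum_\nu a(\nu) e^{k\nu} = \sum_\nu a(\nu) \, \mathrm{ch}_{k\nu}.
\]
Taking $a = 1$ gives (a). Taking $a(\nu) = (\nu,\nu)$ gives $\sum (\nu,\nu)\Delta(k\nu) = \sum (\nu,\nu)$.

The trace form of $\psi^k V$ is $k^2$ times that of $V$. Hence $\sum c(k\nu)\Delta(k\nu) = k^2 \Tr(\Omega \mid V)$. Combining the last two identities, we get the formula in (b) with
\[
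2C_V = \Tr(\Omega \mid V) - \sum_\nu (\nu,\nu).
\]
On each simple factor $\fs_i$, the trace form of $V$ is a multiple $a_i \geq 0$ of the Killing form. Then $2C_V = \sum a_i (\dim \fs_i - \mathrm{rank}\, \fs_i)$, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: AnyRank}, parts (b) and (c)]
We are in the situation of Lemma \ref{L: Reduction}. Let $z_j$ be the eigenvalues of $z$ and $V_j$ the corresponding eigenspaces. Choose $h_1, \ldots, h_b \in H$ whose logarithms $x_i$ form a basis of $\fs$. Write $\Omega = \sum c_{ii'} x_i x_{i'}$, and fix $e$ such that all $p^e c_{ii'}$ lie in $p^{p+1}\Z_p$.

Let $s \in \Z_p$. For an integer $l \geq p+1$, consider the finitely many numbers
\[
\gamma_{j,\nu}(s) := \omega z_j^s \big(1 + p^{e+2l} c(s\nu)\big),
\]
where $\nu$ is a weight of $V_j$. Take $l$ so large that two of them are congruent modulo $p^{3l}$ only when they have the same value of $z_j^s$ and the same value of $c(s\nu)$. Let $\Gamma$ be the image of $H$ in $GL_r(\Z/p^{3l}\Z)$, and choose $y$, $\omega$ and $X$ for this $\Gamma$. (The condition on $l$ does not involve the unit $\omega$.) Apply Proposition \ref{P: Prescribe} with $M = 3l$ and
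\[
w := \sum_{i,i'} p^e c_{ii'} \big(h_i^{p^l} - 1\big)\big(h_{i'}^{p^l} - 1\big).
\]
On every tensor power of $\Z_p^r$ we have $h_i^{p^l} - 1 \equiv p^l x_i$ modulo $p^{2l}$. So on every tensor power the resulting Frobenius element satisfies
\begin{equation}\label{E: heat}
u \equiv 1 + p^{e+2l}\Omega \pmod{p^{3l}}.
\end{equation}

Let $\mathcal O$ be the ring of integers of a finite extension of $\Q_p(\omega)$ containing the $z_j$. The operator $\Omega$ commutes with $H$. So $\psi^k V_j$ is an integer combination of $H$-stable subspaces of $V_j^{\otimes k}$, on each of which $\Omega$ is a scalar $c$. Let $V$ be the intersection of such a subspace with $(\mathcal O^r)^{\otimes k}$. The congruence (\ref{E: heat}) holds on this saturated sublattice. In $\psi^k\rho$ it occurs twisted by $z_j^{k \deg}$. By Proposition \ref{P: Cohomology}, the twisted sheaf contributes $\mathrm{rank}(V)$ eigenvalues congruent to $\omega z_j^k(1 + p^{e+2l}c)$ modulo $p^{3l}$. Its other eigenvalues lie in the fixed discs of part {\it (c)} of that proposition, since $z_j \equiv 1$ modulo $p$.

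There are only finitely many discs of radius $|p^{3l}|$ with centre in $\mathcal O$, so Proposition \ref{P: Integrality} applies. By Lemma \ref{L: Casimir}{\it (a)}, the value of $-m_k$ on such a disc in the residue class of $\omega$ is the sum of $\Delta(k\nu)$ over the pairs $(j,\nu)$ for which $\gamma_{j,\nu}(k)$ lies in the disc. For $k$ close to $s$, these are the pairs for which $\gamma_{j,\nu}(s)$ lies in it.

Suppose now that $L_s(\rho,Z,T)$ is meromorphic on $|T| \leq 1$. Group the spaces $V_j$ according to the value of $z_j^s$. Let $W$ be the sum of one group on which $\fs$ acts non-trivially, and let $\nu$ run over the weights of $W$. Propositions \ref{P: Prescribe} and \ref{P: Integrality} show that
\begin{equation}\label{E: masses}
\sum_{c(s\nu) = c} \Delta(s\nu) \in \Z \qquad \text{for every } c.
\end{equation}
An equality $c(s\nu) = c(s\nu')$ with $(\nu,\delta) \neq (\nu',\delta)$ holds for only finitely many $s$, all of them rational. For all other $s$, the number $(\nu,\delta)$ is constant in each sum (\ref{E: masses}). Then Lemma \ref{L: Casimir}{\it (b)} shows that $C_W s$ is an integer combination of the rational numbers $(\nu,\delta)$. There are only finitely many possibilities for $W$. So in all cases $Ns \in \Z$, for an integer $N \geq 1$ which does not depend on $s$.

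Thus if $Ns \notin \Z$, then $L_s(\rho,Z,T)$ is not meromorphic on $|T| \leq 1$. Write $Z$ as a finite disjoint union of smooth locally closed subvarieties. The $L$-function of one of them is not meromorphic on this disc, and we take it as $Y'$. This proves (b).

In the case of (c), $W$ is the standard representation of $\mathfrak{sl}_r$. Its weights have the same length and distinct values of $(\nu,\delta)$. So for $s \neq 0$, (\ref{E: masses}) says that every $\Delta(s\nu)$ is an integer. By Lemma \ref{L: Casimir}{\it (b)}, $s$ is rational. For the highest weight we have $\Delta(s\nu) = (s+1)\cdots(s+r-1)/(r-1)!$, so $s$ is also an algebraic integer. Hence $s \in \Z$.
\end{proof}

\subsection{$\ell$-adic families}\label{SS: ladic}

Let $\ell \neq p$. Let $f$ be a family of elliptic curves over $Y$, and put $\rho := R^1 f_* \Z_\ell$. Then
\[
\zeta_{s,\ell}(f,T) = Z(Y,T) \, Z(Y,q^sT) / L_s(\rho,Y,T).
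\]
Write $S_n(s) := \sum \alpha^s$, where $\alpha$ runs over the Frobenius eigenvalues of the fibres over $Y(\F_{q^n})$.

\begin{proof}[Proof of Theorem \ref{T: ladic}]
For $k \in \Z$, Grothendieck's trace formula shows that $S_n(k)$ is an integer combination of $n$-th powers of $\ell$-adic units. So the uniform limit $S_n(s)$ is $\ell$-adically almost periodic. Suppose $L_s$ is meromorphic on $|T|_\ell \leq 1$. The proof of Lemma \ref{L: MeroDivisor} shows that $S_n(s)$ has a divisor $m$, and almost periodicity gives $S_n(s) = \sum m(\gamma)\gamma^n$ for all $n$. Hence the Hankel matrix $(S_{i+j}(s))_{i,j \geq 1}$ has finite rank.

Suppose this happens for uncountably many $s \in 2W_\ell$. Let $N := 24 D \cdot \# GL_2(\Z/\ell^2\Z)$, so that every $\alpha^N$ is congruent to 1 modulo $\ell^2$. The set $2W_\ell$ is a finite union of sets $\{k_0 + Nz \mid z \in \Z_\ell\}$ with $k_0$ an even integer. On such a set,
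\[
S_n(k_0 + Nz) = \sum \alpha^{k_0} (\alpha^N)^z
\]
is a convergent power series in $z$. For some $k_0$ and some $R$, the Hankel matrix has rank at most $R$ for infinitely many $z$. By Strassmann's theorem, all its minors of size $R+1$ vanish identically in $z$.

Let $B \subset \overline{\Q}^\times$ be the group generated by all the $\alpha^N$. The numbers $\alpha$ lie in a compositum of quadratic fields, in which every root of unity has order dividing 24. Hence $B$ is torsion free, and the group ring $\overline{\Q}[B]$ is a domain. Sending $[\beta]$ to the function $z \mapsto \beta^z$ embeds this ring in the ring of functions on the positive integers. Therefore the elements
\[
\sigma_n := \sum \alpha^{k_0} [\alpha^N] \in \overline{\Q}[B]
\]
have a Hankel matrix of finite rank. So they satisfy a linear recurrence over the fraction field. It follows that they all lie in the fraction field of $\overline{\Q}[B_0]$, for some finitely generated subgroup $B_0$. Since coset representatives form a basis of $\overline{\Q}[B]$ over $\overline{\Q}[B_0]$, they lie in $\overline{\Q}[B_0]$ itself. Let $K$ be the number field generated by $B_0$.

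Let $\alpha$ come from an ordinary fibre over $\F_{q^n}$ such that the only roots of unity in $\Q(\alpha)$ are $\pm 1$. Then $\Q(\alpha^N) = \Q(\alpha)$ is the endomorphism algebra of the fibre. Any other eigenvalue with the same $N$-th power generates the same field, and so equals $\pm\alpha$. As $k_0$ is even, the coefficient of $[\alpha^N]$ in $\sigma_n$ is a positive integer times $\alpha^{k_0}$. Hence $\alpha^N \in B_0$ and $\Q(\alpha) \subset K$. Thus only finitely many imaginary quadratic fields occur as endomorphism algebras of ordinary fibres.

But the $j$-invariant of the family omits only finitely many values in $\overline{\F}_p$. By Deuring's theorem, every imaginary quadratic field in which $p$ splits is the endomorphism algebra of an ordinary elliptic curve over $\overline{\F}_p$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} J. Achter and R. Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008); arXiv:0707.2110.

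\bibitem{AS-Newton} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. \textbf{130} (1989), 367--406.

\bibitem{AS-Unit} A. Adolphson and S. Sperber, \emph{On unit root formulas for toric exponential sums}, Algebra Number Theory \textbf{6} (2012), 573--585.

\bibitem{Craig} W. Craig, \emph{Pure point spectrum for discrete almost periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{88} (1983), 113--131.

\bibitem{Dwork} B. Dwork, \emph{Normalized period matrices II}, Ann. of Math. \textbf{98} (1973), 1--57.

\bibitem{Ekedahl} T. Ekedahl, \emph{The action of monodromy on torsion points of Jacobians}, Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991, 41--49.

\bibitem{EK} M. Emerton and M. Kisin, \emph{Unit $L$-functions and a conjecture of Katz}, Ann. of Math. \textbf{153} (2001), 329--354.

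\bibitem{GK} E. Grosse-Kl\"onne, \emph{On families of pure slope $L$-functions}, Doc. Math. \textbf{8} (2003), 1--42.

\bibitem{Haessig} C. D. Haessig, \emph{Meromorphy of the rank one unit root $L$-function revisited}, arXiv:1311.1709.

\bibitem{Jouanolou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{Katz} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Modular functions of one variable III, Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem{Milne} J. S. Milne, \emph{Arithmetic duality theorems}, second ed., BookSurge, 2006.

\bibitem{Poschel} J. P\"oschel, \emph{Examples of discrete Schr\"odinger operators with pure point spectrum}, Comm. Math. Phys. \textbf{88} (1983), 447--463.

\bibitem{Wan-Mero} D. Wan, \emph{Meromorphic continuation of $L$-functions of $p$-adic representations}, Ann. of Math. \textbf{143} (1996), 469--498.

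\bibitem{Wan-Annals} D. Wan, \emph{Dwork's conjecture on unit root zeta functions}, Ann. of Math. \textbf{150} (1999), 867--927.

\bibitem{Wan-Higher} D. Wan, \emph{Higher rank case of Dwork's conjecture}, J. Amer. Math. Soc. \textbf{13} (2000), 807--852.

\bibitem{Wan-RankOne} D. Wan, \emph{Rank one case of Dwork's conjecture}, J. Amer. Math. Soc. \textbf{13} (2000), 853--908.

\bibitem{Wan-Lectures} D. Wan, \emph{Lectures on zeta functions over finite fields}, Higher-dimensional geometry over finite fields (G\"ottingen, 2007); arXiv:0711.3651.

\bibitem{Witte} M. Witte, \emph{Unit $L$-functions for \'etale sheaves of modules over noncommutative rings}, arXiv:1309.2493.

\end{thebibliography}

\end{document}
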